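\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Counting central zeros of Dirichlet L-functions]{The Number of Dirichlet L-functions over $\F_p(t)$ Vanishing at the Central Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

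\begin{abstract}
Fix a prime $p$ and a squarefree polynomial $M$ over $\F_p$. There are $N^{2+o(1)}$ Dirichlet characters to the moduli $MP$, where $P$ runs over the primes of norm less than $N$. We prove that at most $N^{1+o(1)}$ of their L-functions vanish at $s=1/2$. When $p\equiv 1 \pmod 4$ and $M$ has a linear factor there is a matching lower bound, so we find the exact exponent with which Chowla's conjecture fails in these families. For $p=2$ the conjecture holds for every squarefree modulus. The method is $p$-adic: a central zero prevents every Galois conjugate of the character from being ordinary, and for a well chosen conjugate this forces $P$ to share a root with a nonzero polynomial of small degree.
\end{abstract}
\maketitle

\section{Introduction}

A conjecture going back to Chowla \cite{Chowla} predicts that $L(1/2,\chi)\neq 0$ for every Dirichlet character $\chi$. Over $\Q$ it is known to hold for a positive proportion of the characters to a large modulus, see Iwaniec and Sarnak \cite{IS}, and for a positive proportion of quadratic characters, by Soundararajan \cite{Sound}.

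Over a rational function field the conjecture is false. For $q$ odd, Li \cite{Li} constructed at least $N^{c-\epsilon}$ quadratic characters of $\F_q(t)$ with conductor of norm less than $N$ and a central zero, where $c$ is $1/2$, $1/3$ or $1/5$ depending on $q$. Donepudi and Li \cite{DL} found examples of higher order. The problem thus becomes one of counting: how many counterexamples are there?

The known upper bounds are far from these lower bounds. After work of Bui and Florea \cite{BF} and of Ellenberg, Li and Shusterman \cite{ELS}, Koymans, Pagano and Shusterman \cite{KPS} proved that the counterexamples have density zero among imaginary quadratic characters when $q\equiv1\pmod 8$. Shen \cite{Shen} extended this to all quadratic characters and all odd $q$, with a saving of $(\log N)^{1/2000}$. For characters of a fixed higher order, David, Florea and Lal\'in \cite{DFL} obtained a positive proportion of nonvanishing. Moments in the family of all characters to a prime modulus were computed by Tamam \cite{Tamam}.

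In this paper we take characters of all orders over a prime field, and bound the number of counterexamples by essentially the square root of the size of the family. In many of these families the bound gives the true exponent.

Let $p$ be a prime. For $f\in\F_p[t]$ put $|f|=p^{\deg f}$, and call a monic irreducible polynomial a prime. For a non-principal Dirichlet character $\chi$ of $\F_p[t]$, let
\[
L(s,\chi)=\sum_{f\text{ monic}}\chi(f)|f|^{-s}.
\]
The character is \emph{even} if it is trivial on $\F_p^*$, and \emph{odd} otherwise.

\begin{Definition}
For a monic squarefree $M\in\F_p[t]$, put
\begin{align*}
X_M(N)&=\{(P,\chi): P\nmid M\text{ prime},\ |P|<N,\ \chi\text{ non-principal modulo }MP\},\\
Z_M(N)&=\{(P,\chi)\in X_M(N): L(1/2,\chi)=0\}.
\end{align*}
\end{Definition}

For fixed $M$, the set $X_M(N)$ has order of magnitude $N^2/\log N$. Taking $M=1$ gives the family of all characters of prime conductor.

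\begin{Theorem}\label{MainThm}
Let $M\in\F_p[t]$ be monic and squarefree.
\begin{enumerate}
\item For every $\epsilon>0$ there is a constant $B_\epsilon$, depending only on $p$ and $\epsilon$, such that
\[ |Z_M(N)|\le B_\epsilon\,|M|^{p+1}N^{1+\epsilon}. \]
\item If $p\equiv1\pmod 4$ and $M$ has a linear factor, then $|Z_M(N)|\gg N/\log N$ for large $N$. Hence
\[ |Z_M(N)|=N^{1+o(1)}. \]
\item If $p=2$, then $Z_M(N)$ is empty. In fact $L(1/2,\chi)\neq0$ for every non-principal character to a squarefree modulus.
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{MainRem}
The proofs of (1) and (3) apply at every $s$ for which $p^{s-1/2}$ is a root of unity. For $p\equiv3\pmod4$, part (2) holds at $s=1/2+\pi i/(2\log p)$ in place of $s=1/2$.

Since (1) is uniform in $M$, it also applies to the squarefree moduli $Q$ having a prime factor of norm greater than $|Q|^{1-\delta}$, which form a positive proportion of all moduli. Those with $|Q|<N$ carry $O(N^{1+(p+2)\delta+\epsilon})$ characters with a central zero.
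\end{Remark}

For a typical prime modulus we can say considerably more.

\begin{Theorem}\label{PrimeThm}
Let $P$ run over the primes of $\F_p[t]$ of degree $n$.
\begin{enumerate}
\item For each $m>1$, fewer than $p^n/m$ of these primes carry a character of order $m$ with $L(1/2,\chi)=0$.
\item Outside a proportion $O(1/n)$ of the primes $P$, at most $\exp(6(\log n)^2)$ of the $p^n-2$ non-principal characters modulo $P$ have $L(1/2,\chi)=0$.
\item Let $n$ be a prime number. Outside a proportion $O((\log n)^2/n)$ of the primes $P$, we have $L(1/2,\chi)\ne0$ for every non-principal even character modulo $P$.
\end{enumerate}
\end{Theorem}

Implied constants may always depend on $p$. The method requires a prime constant field, and for odd $p$ it gives nothing for characters of bounded order. In particular, the true exponent in Li's quadratic family remains unknown.

The idea is easiest to see for $M=1$. The characters of order $m$ modulo $P$ are Galois conjugate, so a central zero of one of them gives each of them a Frobenius eigenvalue of $p$-adic valuation $1/2$. We test for this on a single conjugate, the one congruent modulo $p$ to $f\mapsto f(x)^{(p^n-1)/m}$, where $P(x)=0$. Its Hasse invariant is a nonzero polynomial in $x$ of degree less than $np^n/m$. The factor $m$ saved here cancels the number of characters of order $m$.

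Several ingredients are classical. Galois conjugation was used for nonvanishing by Rohrlich \cite{Rohrlich} and Chinta \cite{Chinta}, who average over the whole orbit. The reduction modulo $p$ of Dirichlet L-polynomials, and its relation with power sums and ordinarity, is studied in \cite{GS,Gekeler,Shiomi}. For $M=1$, our Lemma \ref{nonzero} amounts to Carlitz's nonvanishing criterion for power sums over $\F_p$, see \cite{Carlitz,DV,Sheats}. Generic ordinarity of covers with independent branch points is treated in \cite{Bouw,Blache}. A device related to our choice of conjugate, rotating the digits of an exponent in order to count exceptional primes, appears in recent work on Pellarin L-series \cite{Pellarin}. The lower bound comes from the sign in a functional equation, as in Ulmer \cite{Ulmer}.

\textbf{Outline of paper.} Section 2 shows that a central zero forces a determinant in characteristic $p$ to vanish. Section 3 shows that this determinant is a nonzero polynomial in a root of $P$, and deduces the main counting estimate. Section 4 applies the method to ranks of abelian varieties over cyclotomic function fields. Theorems \ref{MainThm} and \ref{PrimeThm} are proved in Section 5. Section 6 contains an example and some remarks.

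\section{A $p$-adic Interpretation of Vanishing at the Central Point}

Regard $\Qbar$ as a subfield of both $\mathbb{C}$ and $\Qbar_p$, and let $v$ be the valuation with $v(p)=1$. Congruences without a stated modulus are taken in the residue field $\Fbar$. Let $\omega:\Fbar^*\to\Qbar^*$ be the Teichm\"uller character, extended by $\omega(0)=0$.

Put $\cL(u,\chi)=\sum_{f\text{ monic}}\chi(f)u^{\deg f}$, so that $L(s,\chi)=\cL(p^{-s},\chi)$. In this section $\chi$ is primitive modulo a squarefree $Q$ of degree $D\ge1$, unless we say otherwise. Then
\[
\cL(u,\chi)=\sum_{d=0}^{D-1}c_du^d=\prod_{i=1}^{D-1}(1-\alpha_iu).
\]
If $\chi$ is even, one inverse root $\alpha_i$ equals $1$. By Weil's theorem (see \cite{Rosen}), all the other inverse roots are Weil numbers: algebraic integers whose conjugates all have absolute value $\sqrt p$. A Weil number divides $p$, so
\begin{equation}\label{slopes}
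0\le v(\alpha_i)\le1\quad\text{for all }i.
\end{equation}

\begin{Definition}
We call $\chi$ \emph{ordinary} if every $v(\alpha_i)$ is $0$ or $1$. We call a non-principal character, primitive or not, \emph{exceptional} if $\cL(u,\chi)$ has an inverse root equal to $\sqrt p$ times a root of unity.
\end{Definition}

\begin{Lemma}\label{galois}
If $L(1/2,\chi)=0$, then $\chi$ is exceptional. A character is exceptional if and only if the primitive character inducing it is. The group $\Gal(\Qbar/\Q)$ preserves the set of exceptional characters, and an exceptional primitive character is not ordinary.
\end{Lemma}

\begin{proof}
A central zero is the inverse root $\sqrt p$. The inverse roots of a missing Euler factor are roots of unity. The numbers $\zeta\sqrt p$, with $\zeta$ a root of unity, form a Galois stable set and have valuation $1/2$.
\end{proof}

Ordinarity, on the other hand, need not be preserved by the Galois action, and this is the freedom we shall use. We first give a test for it.

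Let $x\in\Fbar$ be a root of a prime $P$. The non-principal characters modulo $P$ are
\[
\chi_{x,j}(f)=\omega(f(x))^j,\qquad 0<j<|P|-1.
\]
For a positive integer with base $p$ expansion $j=\sum_i j_ip^i$, define
\[
H_j(X,t)=\prod_i\bigl(X^{p^i}-t\bigr)^{j_i}\in\F_p[X,t].
\]
Its degree in $X$ is $j$, and its degree in $t$ is the digit sum $\sum_i j_i$. Write $\chi=\prod_{P\mid Q}\chi_{x_P,j_P}$ and put
\[
H_\chi(t)=\prod_{P\mid Q}H_{j_P}(x_P,t)\in\Fbar[t].
\]
Then $H_\chi$ divides $Q^{p-1}$. For monic $f\in\F_p[t]$ we have $f(x)^{p^i}=f(x^{p^i})$, and therefore
\begin{equation}\label{resultant}
\chi(f)\equiv\prod_{f(w)=0}H_\chi(w),
\end{equation}
where the roots are taken with multiplicity.

Over any coefficient ring, let $\cC$ be the linear map
\[
\cC\Bigl(\sum_m b_mt^m\Bigr)=\sum_m b_{pm+p-1}t^m,
\]
a linear version of the Cartier operator. For a polynomial $H$ of degree $e$ in $t$, put $h=\lfloor e/(p-1)\rfloor$. Then
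\begin{equation}\label{eh}
hp\le e+h<(h+1)p.
\end{equation}
Hence $\cC_H:g\mapsto\cC(Hg)$ is an endomorphism of the polynomials of degree less than $h$. We write $\Delta(H)$ for its determinant, which is $1$ if $h=0$.

The next lemma is an instance of Dwork's trace formula \cite{Dwork}.

\begin{Lemma}\label{trace}
We have $\cL(u,\chi)\equiv\det(1-u\,\cC_{H_\chi})$.
\end{Lemma}

\begin{proof}
Lift $H_\chi$ to a polynomial $H$ of the same degree $e$ over the integers of a finite extension of $\Q_p$. By \eqref{resultant}, the series
\[
F(u)=\sum_{f\text{ monic}}u^{\deg f}\prod_{f(w)=0}H(\omega(w))
\]
is congruent to $\cL(u,\chi)$. Put $H^{[k]}(t)=H(t)H(t^p)\cdots H(t^{p^{k-1}})$. The Euler product of $F$ gives
\[
\log F(u)=\sum_{k\ge1}T_k\frac{u^k}{k},\qquad T_k=\sum_{w\in\F_{p^k}}H^{[k]}(\omega(w)).
\]
Let $b_m$ be the coefficient of $t^{m(p^k-1)}$ in $H^{[k]}$. It vanishes for $m>h$, because $H^{[k]}$ has degree $e(p^k-1)/(p-1)$. Orthogonality gives
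\[
T_k=p^kH(0)^k+(p^k-1)(b_1+\dots+b_h).
\]
Since $\cC_H^k(g)=\cC^k(H^{[k]}g)$, the number $b_m$ is the diagonal entry of $\cC_H^k$ at $t^{m-1}$. Thus $b_1+\dots+b_h=\Tr\cC_H^k$, and
\[
F(u)=\frac{\det(1-u\,\cC_H)}{(1-pH(0)u)\det(1-pu\,\cC_H)}.
\]
The denominator is congruent to $1$.
\end{proof}

\begin{Lemma}\label{leading}
Let $e=\deg H_\chi$ and $h=\lfloor e/(p-1)\rfloor$. Then $v(c_{D-1})=D-1-h$.
\end{Lemma}

\begin{proof}
Stickelberger's theorem \cite[\S6.2]{Washington} states that for $0<j<p^n-1$ and any nontrivial additive character $\psi$ of $\F_{p^n}$,
\[
v\Bigl(\sum_{y\in\F_{p^n}}\omega(y)^j\psi(y)\Bigr)=n-\frac{1}{p-1}\sum_ij_i.
\]
Let $\zeta_p$ be a primitive $p$th root of unity. For $\deg f<D$ put $\psi(f)=\zeta_p^a$, where $a$ is the coefficient of $t^{D-1}$ in $f$. This additive character of $\F_p[t]/Q$ is nontrivial on each field factor, since every nonzero ideal contains the class of a monic polynomial of degree $D-1$. So $G(\chi)=\sum_{f\bmod Q}\chi(f)\psi(f)$ is a product of Gauss sums over these factors, and
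\[
v(G(\chi))=D-\frac e{p-1}.
\]

Write $e=h(p-1)+r$. The restriction of $\chi$ to $\F_p^*$ is $\omega^r$. We group the terms of $G(\chi)$ by degree and leading coefficient. If $r=0$, then $c_0+\dots+c_{D-1}=0$, and
\[
G(\chi)=(p-1)(c_0+\dots+c_{D-2})-c_{D-1}=-p\,c_{D-1}.
\]
If $r>0$, the terms of degree less than $D-1$ cancel, and
\begin{equation}\label{oddgauss}
G(\chi)=c_{D-1}\sum_{a\in\F_p^*}\chi(a)\zeta_p^a.
\end{equation}
In both cases $v(G(\chi))=v(c_{D-1})+1-r/(p-1)$, which gives the result.
\end{proof}

\begin{Proposition}\label{criterion}
If $\Delta(H_\chi)\ne0$, then $\chi$ is ordinary. In particular $\Delta(H_\chi)=0$ whenever $\chi$ is exceptional.
\end{Proposition}

\begin{proof}
If $\Delta(H_\chi)\neq0$, then the reduction of $\cL(u,\chi)$ has degree $h$ by Lemma \ref{trace}. So exactly $h$ of the $\alpha_i$ are units. By Lemma \ref{leading}, the valuations of the remaining $D-1-h$ inverse roots add up to $D-1-h$. By \eqref{slopes}, each of them equals $1$.
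\end{proof}

Finally we record what the vanishing of $\Delta$ means. Over a field of characteristic $p$, let $E$ be the kernel of $\cC$. It is spanned by the monomials $t^m$ with $m\not\equiv-1\pmod p$, so it is the space of derivatives of polynomials. Let $E_{<d}$ be the subspace of elements of degree less than $d$.

\begin{Lemma}\label{kernel}
Let $H$ have degree $e$ over a field of characteristic $p$. Then $E_{<e+h}$ has dimension $e$, and $\Delta(H)=0$ if and only if $H$ divides a nonzero element of $E_{<e+h}$.
\end{Lemma}

\begin{proof}
By \eqref{eh}, exactly $h$ integers in $[0,e+h)$ are congruent to $-1$ modulo $p$. A polynomial $g$ of degree less than $h$ is killed by $\cC_H$ exactly when $Hg\in E$.
\end{proof}

\section{Counting Exceptional Characters of a Given Order}

The goal of this section is the following estimate. Let $\nu(m)$ be the number of distinct prime factors of an integer $m$.

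\begin{Proposition}\label{MainProp}
Let $M$ be monic and squarefree of degree $\mu$, and let $m$ divide $p^n-1$. Consider the pairs $(P,\chi)$ in which
\begin{itemize}
\item $P\nmid M$ is a prime of degree $n$;
\item $\chi$ is an exceptional character modulo $MP$ whose component modulo $P$ has order $m$.
\end{itemize}
There are at most $(n+\mu)\,|M|^p\,4^{\nu(m)}p^n$ such pairs. If $M=1$ and $m>1$, then fewer than $p^n/m$ primes $P$ occur in them.
\end{Proposition}

We shall view $\Delta(H_\chi)$ as a polynomial in a root of $P$. The essential point is that this polynomial is not identically zero. The component of $\chi$ modulo $M$ may fail to be ordinary, and we compensate for this by prescribing the lowest digits of $j$.

\begin{Lemma}\label{nonzero}
Let $M$ be monic and squarefree of degree $\mu$, and let $R\in\Fbar[t]$ divide $M^{p-1}$. Let $j$ be a positive integer with $j_i=1$ for $0\le i<(p-1)\mu$. Let $e$ be the degree of $RH_j$ in $t$, and $h=\lfloor e/(p-1)\rfloor$. Then $\Delta(RH_j)\in\Fbar[X]$ is nonzero and has degree at most $hj$.
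\end{Lemma}

\begin{proof}
The matrix of $\cC_{RH_j}$ has size $h$ and its entries have degree at most $j$ in $X$. This gives the degree bound.

Put $b=\sum_ij_i=e-\deg R$. Since $b\ge(p-1)\mu$, we have $h\ge\mu$, and so $e+h\ge p\mu$ by \eqref{eh}. Let $V$ be the space of multiples of $R$ in $E_{<e+h}$, over $\Fbar$.

We claim that $E_{<p\mu}\to\Fbar[t]/(M^{p-1})$ is onto. At each root $z$ of $M$, a given residue class is represented modulo $(t-z)^{p-1}$ by a polynomial of degree at most $p-2$, and this polynomial has an antiderivative $F_z$. Choose $F$ of degree less than $p\mu$ with $F\equiv F_z \pmod{(t-z)^p}$ for every $z$. Then $F'$ lies in $E_{<p\mu}$ and in the given class. This proves the claim, and with Lemma \ref{kernel} it gives $\dim V=e-\deg R=b$.

Choose a basis $G_1,\dots,G_b$ of $V$ consisting of monic polynomials of degrees $m_1<\dots<m_b$. These degrees have two properties.
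\begin{itemize}
\item[(a)] At most $(p-1)\mu$ of them are less than $p\mu$, since $\dim E_{<p\mu}=(p-1)\mu$.
\item[(b)] The others are exactly the integers $m\in[p\mu,e+h)$ with $m\not\equiv-1\pmod p$, since $t^{m-p\mu}M^p\in V$ for every such $m$.
\end{itemize}

Suppose that $\Delta(RH_j)=0$. By Lemma \ref{kernel}, some nonzero element of $V\otimes\Fbar(X)$ is divisible by $H_j$, so it vanishes to order at least $j_i$ at $t=X^{p^i}$. Hence the $b\times b$ matrix of derivatives
\[
W=\Bigl(G_l^{(k)}\bigl(X^{p^i}\bigr)\Bigr),
\]
with rows indexed by the pairs $(i,k)$ with $0\le k<j_i$ and columns by $1\le l\le b$, is singular. We show that this is impossible.

Group the rows according to $i$ and take the Laplace expansion. Its terms are indexed by the decompositions of $\{1,\dots,b\}$ into disjoint sets $I_i$ with $|I_i|=j_i$. Up to sign, each term is the product over $i$ of the Wronskian of $(G_l)_{l\in I_i}$ evaluated at $X^{p^i}$. This Wronskian has degree at most $\sum_{l\in I_i}m_l-\binom{j_i}2$, and its coefficient in that degree is the Vandermonde product
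\begin{equation}\label{vandermonde}
\prod_{\substack{l,l'\in I_i\\ l<l'}}(m_{l'}-m_l).
\end{equation}
So the term has degree at most
\begin{equation}\label{degree}
\sum_ip^i\sum_{l\in I_i}m_l-\sum_ip^i\binom{j_i}2.
\end{equation}
If $i<i'$ and some $l\in I_i$ exceeds some $l'\in I_{i'}$, then exchanging $l$ and $l'$ increases \eqref{degree} by $(p^{i'}-p^i)(m_l-m_{l'})>0$. Thus \eqref{degree} is maximized by a single decomposition, the one in which $I_0,I_1,\dots$ are successive intervals.

In that decomposition the first $(p-1)\mu$ sets are singletons, and by (a) they contain every $l$ with $m_l<p\mu$. By (b), each later set picks out at most $p-1$ successive members of the sequence of integers not congruent to $-1$ modulo $p$. Such members are distinct modulo $p$. Hence all the products \eqref{vandermonde} are nonzero in $\F_p$, and this term attains the degree \eqref{degree}. Every other term has smaller degree, so $\det W\neq0$.
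\end{proof}

To prescribe the digits at small cost we use the sieve of Eratosthenes.

\begin{Lemma}\label{sieve}
Let $m,c\ge1$ and $\gcd(a_0,c,m)=1$. There is an integer $a\equiv a_0\pmod c$, coprime to $m$, with $1\le a\le4^{\nu(m)}c$.
\end{Lemma}

\begin{proof}
Write $\nu=\nu(m)$. The progression has $4^\nu$ members in this range, and none is divisible by a prime dividing both $c$ and $m$. Inclusion--exclusion over the other primes $\ell\mid m$ leaves at least $4^\nu\prod_\ell(1-1/\ell)-(2^\nu-1)\ge1$ members.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MainProp}]
Both $m$ and $(p^n-1)/m$ are prime to $p$. By Lemma \ref{sieve} with $c=|M|^{p-1}=p^{(p-1)\mu}$, there is an integer $a$ coprime to $m$, with $1\le a\le 4^{\nu(m)}|M|^{p-1}$, such that the lowest $(p-1)\mu$ digits of
\[
j=a\,\frac{p^n-1}{m}
\]
all equal $1$. If $a\ge m$, the trivial bound $m|M|p^n$ for the number of pairs is sufficient. So assume $a<m$.

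For each $P$ choose a root $x_P$. Then $\chi_{x_P,j}$ has order $m$. Since $(\F_p[t]/P)^*$ is cyclic, $\Gal(\Qbar/\Q)$ permutes the $\varphi(m)$ characters of order $m$ modulo $P$ transitively. By Lemma \ref{galois}, each of them is the component of the same number of exceptional characters modulo $MP$. The number of pairs in the proposition is therefore
\[
\varphi(m)\cdot\bigl|\{(P,\eta):\eta\text{ a character modulo }M,\ \eta\chi_{x_P,j}\text{ exceptional}\}\bigr|.
\]

Fix $\eta$. Let $R=H_{\eta^*}$, where $\eta^*$ is the primitive character inducing $\eta$, and let $R=1$ if $\eta$ is principal. If $\eta\chi_{x_P,j}$ is exceptional, then so is the primitive character $\eta^*\chi_{x_P,j}$. By Proposition \ref{criterion}, $x_P$ is then a root of $\Delta(RH_j)$. This polynomial does not depend on $P$. By Lemma \ref{nonzero} it is nonzero of degree at most $hj\le(n+\mu)j$. So the number of pairs is at most
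\[
\varphi(m)\,|M|\,(n+\mu)\,j\le(n+\mu)\,|M|^p\,4^{\nu(m)}p^n.
\]

If $M=1$ and $m>1$, take $a=1$. Then $\Delta(H_j)\in\F_p[X]$ is nonzero of degree at most $nj$, and it is divisible by $P(X)$ for every $P$ that occurs. So at most $j<p^n/m$ primes occur.
\end{proof}

\section{An Application to Ranks of Abelian Varieties}

As in \cite{Li}, zeros of Dirichlet L-functions correspond to points on constant abelian varieties. To treat all such varieties we need the analogue of Theorem \ref{MainThm}(1), with $M=1$, at an arbitrary Weil number.

\begin{Proposition}\label{anypoint}
Let $\alpha$ be a Weil number and $\epsilon>0$. The number of non-principal characters $\chi$ modulo primes of degree $n$ with $\cL(\alpha^{-1},\chi)=0$ is $O_{\alpha,\epsilon}(p^{n(1+\epsilon)})$.
\end{Proposition}

\begin{proof}
Complex conjugation replaces $\alpha$ by $p/\alpha$ without changing the count, so we may assume $v(\alpha)<1$. We first find, for every $j>0$, a nonzero $\Phi_j\in\Fbar[X]$ of degree at most $hj$ which vanishes at $x$ whenever $\cL(\alpha^{-1},\chi_{x,j})=0$. Here $e$ and $h$ are the integers attached to $H_j$.

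If $v(\alpha)>0$, take $\Phi_j=\Delta(H_j)$, by Proposition \ref{criterion} and Lemma \ref{nonzero}. Suppose $v(\alpha)=0$. Let $\lambda=1$ if $p-1$ divides $e$, which is the case where $\chi_{x,j}$ is even, and let $\lambda=0$ otherwise. The operator $\cC_{H_j}$ preserves the polynomials of degree less than $h-\lambda$; call its restriction $\cC'$. If $\lambda=1$, it acts on the one-dimensional quotient by the leading coefficient $(-1)^e=1$. So Lemma \ref{trace} gives
\[
\frac{\cL(u,\chi_{x,j})}{(1-u)^\lambda}\equiv\det(1-u\,\cC')\big|_{X=x}.
\]
Let $\Phi_j=\det(1-u_0\,\cC')$, where $u_0$ is the reduction of $\alpha^{-1}$. At $X=0$ we have $H_j=\pm t^e$. For $k<h-\lambda$ we have $e>(p-1)(k+1)$, so $\cC(t^{e+k})$ is zero or a monomial of degree greater than $k$. Thus $\cC'$ is nilpotent at $X=0$, and $\Phi_j(0)=1$.

Now fix an order $m\mid p^n-1$. Choose $c$ such that the largest abelian subfield of $\Q(\alpha)$ lies in $\Q(\zeta_c)$, and put $c'=\gcd(c,m)$. Every automorphism of $\Q(\zeta_m)$ over $\Q(\zeta_{c'})$ extends to an automorphism of $\Qbar$ fixing $\alpha$. So for $a$ coprime to $m$, whether $\alpha$ is an inverse root for $\chi_{x,(p^n-1)/m}^{\,a}$ depends only on $a$ modulo $c'$. By Lemma \ref{sieve}, each unit class modulo $c'$ has a representative $a\le4^{\nu(m)}c$ coprime to $m$.

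If $m>4^{\nu(m)}c$, every prime carrying a character of order $m$ with inverse root $\alpha$ therefore shares a root with one of at most $c$ polynomials $\Phi_j$, with $j\le4^{\nu(m)}c\,p^n/m$ and $h\le n$. This gives at most $c^2n\,4^{\nu(m)}p^n$ characters of order $m$. For $m\le4^{\nu(m)}c$ the same bound is trivial. Finally,
\begin{equation}\label{divisor}
\sum_{m\mid p^n-1}4^{\nu(m)}\le\tau(p^n-1)^3\ll_\epsilon p^{\epsilon n},
\end{equation}
where $\tau$ is the divisor function.
\end{proof}

Let $K_P$ be the cyclotomic function field obtained by adjoining to $\F_p(t)$ the $P$-torsion of the Carlitz module. It has degree $|P|-1$ over $\F_p(t)$.

\begin{Corollary}
Let $A$ be an abelian variety over $\F_p$ and $\epsilon>0$. The average of $\rank A(K_P)$ over the primes $P$ of degree $n$ is $O_{A,\epsilon}(p^{\epsilon n})$.
\end{Corollary}

\begin{proof}
The field $K_P$ has constant field $\F_p$. The Frobenius eigenvalues of its Jacobian $J$ are the inverse roots, other than $1$, of the polynomials $\cL(u,\chi)$ for non-principal $\chi$ modulo $P$ \cite{Rosen}. The rank of $A(K_P)$ is that of $\Hom(J,A)$. By Tate's theorem \cite{Tate}, this is the number of pairs consisting of an eigenvalue of $J$ and an equal eigenvalue of $A$, counted with multiplicity. Each character contributes fewer than $n$ eigenvalues to $J$. Apply Proposition \ref{anypoint} to each eigenvalue of $A$, and divide by the number of primes, which is $\gg p^n/n$.
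\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{MainThm}(1)]
Characters with a central zero are exceptional. Sum the bound of Proposition \ref{MainProp} over $m\mid p^n-1$, using \eqref{divisor} and $n+\mu\le n|M|$. Then sum over the degrees $n$ with $p^n<N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}(2)]
We allow any odd $p$, so as to cover Remark \ref{MainRem}. After a translation of $t$ we may assume $t\mid M$. Passing from the modulus $tP$ to the modulus $MP$ does not remove zeros, so we work modulo $tP$.

Let $n=2k$ and $q=p^k$. Let $z$ be a non-square in $\F_q$ of degree $k$ over $\F_p$, with minimal polynomial $S$, and let $x^2=z$. Then $x^q=-x$, and $P(t)=S(t^2)$ is a prime of degree $n$ with root $x$. There are $(1+o(1))\,q/(2k)$ primes of this form.

Let $\eta$ be the quadratic character of $\F_p^*$. Let $\theta$ be a nontrivial character of $\F_{q^2}^*$ which is trivial on $\F_q^*$ and on $x$. Since $x$ has order $2$ in $\F_{q^2}^*/\F_q^*$, there are $(q-1)/2$ choices of $\theta$. Put
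\[
\chi(f)=\eta(f(0))\,\theta(f(x)).
\]
This character is primitive modulo $tP$ and restricts to $\eta$ on $\F_p^*$. So $\cL(u,\chi)=\sum_d c_du^d$ has $n$ inverse roots, all of absolute value $\sqrt p$.

The map $f(t)\mapsto(-1)^df(-t)$ permutes the monic polynomials of degree $d$. Since $\theta^{q+1}=1$, we have $\theta(f(-x))=\theta(f(x)^q)=\overline{\theta(f(x))}$. It follows that
\begin{equation}\label{symmetry}
\overline{c_d}=\eta(-1)^dc_d.
\end{equation}

Next we compute $c_n$. By Lagrange interpolation at the roots of $tP$, the coefficient of $t^n$ in a polynomial $f$ of degree at most $n$ is
\[
\frac{f(0)}{P(0)}+\Tr\frac{f(x)}{xP'(x)},
\]
where $\Tr$ is the trace from $\F_{q^2}$ to $\F_p$. So \eqref{oddgauss} gives
\[
c_n=\eta(P(0))\,\theta(xP'(x))\sum_{y\in\F_{q^2}^*}\theta(y)\zeta_p^{\Tr y}.
\]
Here $P(0)$ is $(-1)^k$ times the norm of the non-square $z$, so $\eta(P(0))=-\eta(-1)^k$. Also $xP'(x)=2zS'(z)\in\F_q^*$, so the second factor is $1$. The sum of $\zeta_p^{\Tr y}$ over a coset of $\F_q^*$ is $q-1$ for the coset $x\F_q^*$, on which $y+y^q=0$, and is $-1$ for every other coset. So the last sum equals $q\,\theta(x)=q$, and
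\begin{equation}\label{sign}
c_n=-\eta(-1)^kp^k.
\end{equation}

Let $\gamma=\sqrt p$ if $p\equiv1\pmod4$, and $\gamma=i\sqrt p$ if $p\equiv3\pmod 4$. Thus $\gamma^2=\eta(-1)p$. Divide the $n$ inverse roots by $\gamma$. By \eqref{symmetry} the resulting multiset is stable under inversion, and by \eqref{sign} its product is $-1$. So $-1$ occurs in it an odd number of times. As $n$ is even, $1$ also occurs an odd number of times. Hence $\cL(\gamma^{-1},\chi)=0$.

We have found $(1/2+o(1))\,p^n/n$ such characters for each large even $n$. Taking the largest even $n$ with $p^n<N$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}(3)]
By Lemma \ref{galois} we may assume that $\chi$ is primitive. For $p=2$ the polynomial $H_\chi$ is squarefree, and $h=e$. Every element of $E_{<2e}$ over $\overline{\F}_2$ is a square $G^2$ with $\deg G<e$. If $H_\chi$ divides $G^2$, then it divides $G$, so $G=0$. Thus $\Delta(H_\chi)\ne0$ by Lemma \ref{kernel}, and $\chi$ is not exceptional by Proposition \ref{criterion}.
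\end{proof}

\begin{proof}[Proof of Theorem \ref{PrimeThm}(1) and (2)]
Part (1) is the last assertion of Proposition \ref{MainProp}.

For (2), let $n$ be large, $\kappa=1/\log n$ and $y=\exp(3(\log n)^2)$. The integer $p^n-1$ has $O(n)$ prime factors $\ell$. Separating those with $\ell\le n$ from the rest gives $\sum_{\ell\mid p^n-1}\ell^{\kappa-1}\ll\log\log n$. Hence
\[
\sum_{\substack{m\mid p^n-1\\ m>y}}\frac1m\le y^{-\kappa}\prod_{\ell\mid p^n-1}(1-\ell^{\kappa-1})^{-1}\le n^{-3}(\log n)^{O(1)}.
\]
By (1), only $O(p^n/n^2)$ primes of degree $n$ carry a character of order greater than $y$ with a central zero. These form a proportion $O(1/n)$ of the primes. Modulo any prime there are at most $y^2$ characters of order at most $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PrimeThm}(3)]
We may assume $n>p$. The order $m$ of an even character divides $(p^n-1)/(p-1)$. A prime factor $\ell$ of this number cannot divide $p-1$, since it would then divide $n$. So $p$ has order $n$ modulo $\ell$, and $\ell\equiv1\pmod n$. In particular $\ell$ is odd.

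Suppose that $m$ is a power of $\ell$ and that $L(1/2,\chi)=0$. Since $p$ is unramified in $\Q(\zeta_m)$, this field does not contain $\sqrt p$. So $\cL(u,\chi)$ vanishes at both of $u=\pm p^{-1/2}$. Modulo a prime $\mathfrak l$ of $\Q(\zeta_m,\sqrt p)$ above $\ell$, we have $\chi(f)\equiv1$ for all monic $f$ of degree less than $n$. Thus
\[
\sum_{d<n}(\pm\sqrt p)^d\equiv0\pmod{\mathfrak l},\qquad\text{and so}\qquad(\pm\sqrt p)^n\equiv1\pmod{\mathfrak l},
\]
for both signs. This is impossible, because $n$ and $\ell$ are odd.

It remains to treat the orders $m$ with at least two distinct prime factors. There are $O(n)$ primes $\ell$ dividing $(p^n-1)/(p-1)$, all congruent to $1$ modulo $n$. Hence $\sigma=\sum_\ell1/(\ell-1)\ll(\log n)/n$. The sum of $1/m$ over the remaining orders is at most
\[
\prod_\ell\Bigl(1+\frac1{\ell-1}\Bigr)-1-\sigma\ll\sigma^2\ll\frac{(\log n)^2}{n^2}.
\]
By part (1), these orders account for a proportion $O((\log n)^2/n)$ of the primes.
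\end{proof}

\section{An Example and Remarks}

The upper and lower bounds can be compared by hand in the first case. Take $p=5$, $M=t$, $n=2$ and $m=3$, with the quadratic character modulo $t$. Then $R=t^2$, and $(p^n-1)/m=8$ has digits $3$ and $1$. So
\[
RH_8=t^2(X-t)^3(X^5-t),\qquad e=6,\qquad h=1.
\]
The determinant is the coefficient of $t^4$, namely
\[
\Delta(RH_8)=3X^6+3X^2=3X^2(X^2-2)(X^2-3).
\]
By Proposition \ref{criterion}, among the ten primes of degree $2$ only $t^2-2$ and $t^2-3$ can give a central zero of this type. These are exactly the primes used in the proof of Theorem \ref{MainThm}(2), and the corresponding characters have $\cL(u,\chi)=1-5u^2$.

Central zeros also occur for prime conductors. Let $p\equiv1\pmod4$ and keep the notation of the proof of Theorem \ref{MainThm}(2). Then $x^{(q^2-1)/2}=(-1)^{(q+1)/2}=-1$, so $P(t^2)$ is prime. Regard $\theta$ as a character modulo $P$. Composing it with the norm from $\F_p(\sqrt t\,)$, and renaming $\sqrt t$ as $t$, gives a character of conductor $P(t^2)$ whose L-function is $L(s,\theta)L(s,\chi)$. Hence
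\[
\frac{N^{1/2}}{\log N}\ll|Z_1(N)|\ll_\epsilon N^{1+\epsilon}.
\]
We do not know the true exponent for $M=1$. Any upper bound with exponent less than $1$ would contain a power saving for characters of prime conductor and of each fixed order.

Lastly, the assumption that the constant field is $\F_p$ is essential in Proposition \ref{criterion}. Over a larger field the generic Newton polygon of a tame character can have slopes strictly between $0$ and $1$, and when the field has square order it can have the slope $1/2$. We expect Theorem \ref{MainThm}(1) to hold for every finite constant field and fixed $M$, but we have not proved this.

\end{document}
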